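# Ergodicity of planar billiards whose convex walls may be flat to any order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a piecewise smooth semi-dispersing billiard, in the plane or on a flat two-torus, is ergodic unless the table is a rational polygon. Corners and cusps are allowed, and the curvature of the walls may vanish to any order on any closed set. If some wall is not straight, the billiard is also hyperbolic. This answers a question of Gutkin. The basic example is an arbitrary polygon from which a smooth convex scatterer has been removed.

## 1. Introduction

In this paper we determine which two-dimensional semi-dispersing billiards are ergodic. The table $Q$ is bounded by finitely many smooth walls, each convex as seen from inside $Q$, so that its curvature $\kappa$ is nonnegative. We place no restriction on the zero set of $\kappa$ or on the angles at which walls meet.

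When $\kappa>0$, ergodicity goes back to Sinai [Si]; see also [BS, CM], and Reháček [Re] for tables with cusps. Chernov and Zhang [CZ] studied tables with isolated flat points of finite order. The main tool for semi-dispersing tables has been the local ergodic theorem of Sinai and Chernov [SC, KSS]. Chernov and Simányi [CS] removed its hypothesis on singular trajectories in the planar case.

A local ergodic theorem gives no information about trajectories that never meet a point where $\kappa>0$. If the flat part of the boundary comes from a rational polygon, such trajectories can be handled by unfolding. In general it was not known whether they form a null set, even for an irrational polygon with one disc removed. Gutkin [Gu, Problem 4] asked whether every semi-dispersing table with a curved wall is hyperbolic.

When $\kappa\equiv0$, ergodicity was proved for generic polygons by Kerckhoff, Masur and Smillie [KMS], and for well approximable ones by Vorobets [Vo]. A recent preprint of OpenAI [OA], building on Forni and Moll [FM], proves it for all irrational triangles. The analogous question for smooth closed surfaces of nonpositive curvature is treated in [Le, RRW].

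We call $Q$ a *rational polygon* if all walls are straight and the angle between any two of them lies in $\pi\mathbb Q$. The precise hypotheses on $Q$ are Assumptions 2.1 and 2.2 below.

**Theorem 1.** *The billiard flow of a semi-dispersing table $Q$ is ergodic if and only if $Q$ is not a rational polygon. If some wall is not straight, the collision map has a positive Lyapunov exponent almost everywhere.*

**Remark.** For polygons our proof is essentially that of [OA]. The contribution of this paper is the treatment of curved walls. We do not address mixing or higher dimensions.

**Organization of the paper.** In §2 we state the assumptions and a more precise result, Theorem 2. Section 3 collects geometric preliminaries. In §§4–5 we show that invariant functions are locally constant at curved walls. Sections 6–7 use only that conclusion and complete the proof. Examples are given in §8, and two elementary lemmas are proved in the appendices.

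Before starting, we explain how the argument relates to [OA]. There an invariant function is mollified in position at a scale $\delta$ and inserted into an energy identity. In a polygon, mollification commutes with the flow except near finitely many vertices. At a curved wall it does not, and the commutator is large.

For smooth functions that obey the law of reflection, a convex wall contributes a term of favorable sign to the identity, as in [Es, IS]. We recover that sign for bounded measurable functions by averaging over $\delta$. Up to a bounded error, the wall term is the $\delta$-derivative of a definite quadratic form (Lemma 4.4). The errors can be summed up to the grazing set, whatever the order of vanishing of $\kappa$.

The resulting estimate forces an invariant function to be constant on all rays that hit a given curved arc. The arc can then be replaced by its chord without destroying invariance. There may be infinitely many such arcs, so this produces a family of polygons with an unbounded number of vertices. In §7 we adapt the rigidity argument of [OA] to that family, using a weight that absorbs the cutoff near the new vertices.

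## 2. Definitions, assumptions, and the main result

We write $v_\theta=(\cos\theta,\sin\theta)$ and $v_\theta^\perp=v_{\theta+\pi/2}$. The symbol $\nabla$ denotes the gradient in position, and
$$X=v_\theta\cdot\nabla,\qquad Y=v_\theta^\perp\cdot\nabla .$$

**Assumption 2.1.** The table $Q$ is a connected, relatively compact open subset of $\mathbb R^2$ or of a flat two-torus. Its boundary is a nonempty finite union of compact embedded arcs, the *walls*. They meet only at their endpoints, the *corners*. Along the interior of each wall, $Q$ lies on exactly one side.

Parametrize each wall by arc length, $s\mapsto\gamma(s)$, with $Q$ on the left. Write $\gamma'(s)=v_{\alpha(s)}$ and $\kappa=-\alpha'$. Let $d(s)$ be the distance along the wall to its nearer end.

**Assumption 2.2.** Up to and including its endpoints, each wall is either $C^\infty$ with $\kappa\ge0$, or $C^3$ with $\kappa>0$.

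The collision space $\mathcal M$ consists of the pairs $z=(s,\varphi)$ with $s$ interior to a wall and $0<\varphi<\pi$. The outgoing and incoming directions at $z$ are $\theta^\pm(z)=\alpha(s)\pm\varphi$. We set
$$\lambda=\sin\varphi,\qquad d\mu=\lambda\,ds\,d\varphi .$$

A trajectory is *regular* if it avoids corners and tangencies. Almost every trajectory is regular and defined for all time. The flow on $Q\times S^1$ preserves $dx\,d\theta$, and the collision map $T$ preserves $\mu$ [CFS, Chapter 6]. An *invariant function* is a measurable function on $Q\times S^1$ that is constant on almost every trajectory. It has a value $f(s,\varphi)$ at almost every collision.

**Theorem 2.** *Under Assumptions 2.1 and 2.2, every invariant function agrees almost everywhere with a function of $\theta$ alone.*

## 3. Geometric preliminaries

### 3.1. Reductions

By passing to level sets we may assume that the invariant function $f$ takes only the values $0$ and $1$. By adding corners we may assume that $\int\kappa\,ds\le1/10$ on every wall.

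If $Q$ lies in a torus, cut the torus into small parallelograms along closed geodesics that avoid the corners and cross the walls transversally. Count the crossing points as corners from now on. In §§3–5 only, place the pieces of $Q$ apart in the plane, and regard each cut as a pair of straight *transparent* walls. A ray that arrives at one leaves from the other in the same direction. Connectedness is not used in those sections.

### 3.2. The clearance of a line

An oriented line $\Lambda=\{x\cdot v_\theta^\perp=b\}$ has coordinates $(b,\theta)\in\mathbb R\times S^1$. Let $\Lambda_z^\pm$ be the line through $\gamma(s)$ with direction $\theta^\pm(z)$. The maps $z\mapsto\Lambda^\pm_z$ have bounded multiplicity and locally carry $\mu$ to $db\,d\theta$.

Let $\mathcal S$ be the set of lines that pass through a corner or are tangent to a wall. It is a finite union of compact Lipschitz curves. The *clearance* $\operatorname{cl}(\Lambda)$ is the minimum of $\operatorname{dist}(\Lambda,\mathcal S)$ and the squared sines of the angles at which $\Lambda$ meets the walls.

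**Lemma 3.1.**

(a) *The function $\operatorname{cl}$ is Lipschitz.*

(b) *For $t\le1$ the set $\{\operatorname{cl}\le t\}$ has measure $O(t)$.*

(c) *For some $C_0\ge1$ we have $\operatorname{cl}(\Lambda_z^\pm)\le C_0\,\lambda\min(\lambda,d(s))$.*

*Proof.* Off $\mathcal S$ the intersections with the walls are transversal and move differentiably. Differentiating $b=\gamma(s)\cdot v^\perp_\theta$ gives $|\sin(\theta-\alpha)\,ds|\le C(|db|+|d\theta|)$. Hence $\sin^2(\theta-\alpha(s))$ has bounded gradient in $(b,\theta)$. Since $\operatorname{cl}\le\operatorname{dist}(\cdot,\mathcal S)$, this proves (a).

Part (b) holds because $\mathcal S$ has finite length and $\mu\{\lambda^2\le t\}=O(t)$. If $d(s)\ge\lambda$, part (c) is immediate. Otherwise a corner lies within $\lambda d(s)+Cd(s)^2\le C\lambda d(s)$ of the line. ∎

### 3.3. Diverging beams

A tangent vector $(\dot s,\dot\varphi)$ to $\mathcal M$ is *diverging* if $\dot\theta^+=\dot\varphi-\kappa\dot s$ is nonzero and $\dot s\,\dot\theta^+\le0$. Along the forward trajectory, let $p(t)=|\dot\theta|$ and $j(t)=|v_\theta^\perp\cdot\dot x|$ be its angular and transversal sizes.

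During flight $p$ is constant and $j'=p$. At a reflection $j$ is continuous and $p$ increases by $2\kappa j/\lambda$. This is the mirror formula, obtained by differentiating $\theta^++\theta^-=2\alpha(s)$. Consequently
$$p(t)\ge p(0)>0,\qquad j(0)<j(t)\le j(0)+t\,p(t)\quad\text{for }t>0.\tag{3.1}$$

## 4. The energy estimate

Fix a radial function $\varrho\in C_c^\infty(\{|x|<1\})$ with $\varrho\ge0$ and $\int\varrho=1$. Put $\rho(b)=\int\varrho(t,b)\,dt$ and $G=\rho*\rho$. Let $\varrho_\delta$ and $\rho_\delta$ be the rescalings of mass one, and let $Q_N$ be the set of points of $Q$ at distance more than $1/N$ from the walls.

**Proposition 4.1.** *There is $C$ such that, for each large $N$, one can find $\delta\in[1/(2N),1/N]$ for which $f_N=(\varrho_\delta\otimes\rho_{1/N})*f$ satisfies*
$$\|\nabla f_N\|^2_{L^2(Q_N\times S^1)}\le CN.\tag{4.1}$$

Throughout this section $0<\delta\le1/N$ and $N\le R\le\delta^{-2}$. We fix a large constant $L$, depending only on $Q$, and set
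$$\mathcal M_N=\{z:\lambda\min(\lambda,d(s))\ge L/N\},\qquad \ell=\delta/\lambda .$$
Thus $\ell\le\min(\lambda,d(s))/L$ on $\mathcal M_N$.

Cut $(0,\pi)$ at the points $2^{-n}\pi$ and $\pi-2^{-n}\pi$, $n\geq1$, into intervals $I_i$ of length $\lambda_i$. Let $\tilde I_i$ be the union of $I_i$ and its two neighbors, so that $\lambda\approx\lambda_i$ on $\tilde I_i$. Only intervals with $\lambda_i^2\gtrsim L/N$ meet $\mathcal M_N$.

### 4.1. Truncation and regularization

Let $w=f$ on flights whose line has clearance at least $C_0L/N$, and $w=0$ on the other flights. For fixed $\theta$, the flights whose lines avoid $\mathcal S$ form finitely many strips. On each strip $w$ is a function of $b$, and we put $u=\rho_\delta*_bw$ there.

For each $\theta$, the function $u_\theta=u(\cdot,\theta)$ is smooth up to the walls and vanishes near the corners. Moreover $Xu=0$, $|Yu|\le C/\delta$, and $u=\varrho_\delta*_xw$ on $Q_N$.

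We use the odd kernel
$$h_R(t)=\frac{G(Nt)-G(Rt)}{t}=-\int_N^RG'(rt)\,dr .$$
It is supported in $|t|\le2/N$, and
$$|\hat h_R(k)|=\int_{|k|/R}^{|k|/N}\hat G\le C\min(1,R/|k|),\qquad \int|t\,h_R(t)|\,dt\le C/N.\tag{4.2}$$

Since $du_\theta\wedge du_{\theta'}=\sin(\theta'-\theta)\,Yu_\theta\,Yu_{\theta'}\,dx$, Stokes' theorem gives the following form of Mukhometov's identity [Mu]:
$$V_N-V_R=\iint h_R(\theta'-\theta)\int_{\partial Q}u_\theta\,du_{\theta'}\;d\theta\,d\theta',\tag{4.3}$$
where
$$V_r=\int_Q\iint G(r(\theta'-\theta))\frac{\sin(\theta'-\theta)}{\theta'-\theta}\,Yu_\theta\,Yu_{\theta'}\,d\theta\,d\theta'\,dx .$$
The kernel of $V_r$ is a product of positive definite functions. Hence
$$0\le V_r\le C\delta^{-2}/r.\tag{4.4}$$

We next write the right side of (4.3) on the collision space. For $z\in\mathcal M_N$ and $\sigma=\pm$, the signed distance from $\gamma(t)$ to $\Lambda_z^\sigma$ is
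$$\beta_z^\sigma(t)=\int_s^t\sin\big(\varphi+\sigma(\alpha(s)-\alpha(t'))\big)\,dt'.$$
Its derivative is at least $\lambda/2$ for $|t-s|\le10\ell$. Let $\psi^\sigma_z=\rho_\delta(\beta^\sigma_z)$ on that interval, and $\psi_z^\sigma=0$ elsewhere. Then $\psi_z^\sigma$ is supported in $|t-s|\le2\ell$.

For $F$ supported in $\mathcal M_N$ define
$$P^\sigma F(t,\theta)=\int\psi_z^\sigma(t)F(z)\,\lambda\,ds,$$
where $z=(s,\varphi)$ is determined by $\theta^\sigma(z)=\theta$. The outgoing and incoming boundary values $w^\pm$ of $w$ are supported in $\mathcal M_N$ by Lemma 3.1(c), and
$$u(\gamma(t),\theta)=P^+w^+(t,\theta)+P^-w^-(t,\theta).$$
At each $t$ the angular supports of these two terms are at least $\sqrt{L/N}$ apart, so $h_R$ does not couple them. The right side of (4.3) is therefore $\sum_\sigma W^\sigma(w^\sigma,w^\sigma)$, where
$$W^\sigma(F_1,F_2)=\iint h_R(\theta'-\theta)\int P^\sigma F_1(t,\theta)\,\partial_tP^\sigma F_2(t,\theta')\,dt\,d\theta\,d\theta'.\tag{4.5}$$

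**Notations.** For $z$ and $z'=(s',\varphi')$ over the same wall, write $\lambda'=\sin\varphi'$, $\ell'=\delta/\lambda'$, and
$$y=s'-s,\qquad\Delta=\varphi'-\varphi,\qquad a=\alpha(s)-\alpha(s'),\qquad\bar\kappa=a/y\ge0 .$$

Changing variables in (4.5), we obtain
$$W^\sigma(F_1,F_2)=\sigma\iint h_R(\Delta-\sigma a)\,k^\sigma\,F_1(z)F_2(z')\,d\mu(z)\,d\mu(z'),\qquad k^\sigma=\int\psi^\sigma_z\,d\psi^\sigma_{z'}.\tag{4.6}$$
In this integral and its variants below, only pairs with $|y|\le2\ell+2\ell'$ and $|\Delta|\le|a|+2/N$ contribute. For such pairs in $\mathcal M_N$,
$$|\Delta|\le C\min(\lambda,\lambda')/L,\qquad|y|\le5\ell.\tag{4.7}$$
In particular, $\varphi\in I_i$ implies $\varphi'\in\tilde I_i$.

**Lemma 4.2.** *If $F_1,F_2$ are supported in $\mathcal M_N$, then*
$$\int_0^{1/N}\sup_R|W^\sigma(F_1,F_2)|\,d\delta\le C\|F_1\|_{L^2(\mu)}\|F_2\|_{L^2(\mu)} .$$

*Proof.* By (4.7) and Cauchy–Schwarz, it suffices to treat functions $F$ supported over one wall and one interval $I_i$. For fixed $\theta$, regard $F$ as a function $F_\theta$ of $b$. Then $P^\sigma F(t,\theta)=(\rho_\delta*F_\theta)(b(t))$ with $b(t)=\gamma(t)\cdot v_\theta^\perp$, and this function is supported in an interval on which $|b'|\approx\lambda_i$.

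The $\dot H^{1/2}(\mathbb R)$ seminorm is invariant under dilations and changes by a bounded factor under bi-Lipschitz maps. By Plancherel,
$$\int_0^{1/N}\|P^\sigma F\|^2_{L^2_\theta\dot H^{1/2}_t}\,d\delta\le C\iint|\hat F_\theta(k)|^2\int_0^\infty|k|\,|\hat\rho(\delta k)|^2\,d\delta\,dk\,d\theta\le C\|F\|_{L^2(\mu)}^2 .$$
By (4.2), the form (4.5) is bounded by a constant times the product of the two $L^2_\theta\dot H^{1/2}_t$ seminorms. ∎

### 4.2. Error analysis

For a straight wall, both kernels $k^\pm$ equal
$$k^0=\int\rho_\delta(\lambda(t-s))\,\partial_t\big[\rho_\delta(\lambda'(t-s'))\big]\,dt .$$
Introduce the Gram kernel
$$\Phi_\delta(z,z')=\delta\int\rho_\delta(\lambda(t-s))\,\rho_\delta(\lambda'(t-s'))\,dt .$$
For fixed $\lambda,\lambda'$ it is a compactly supported smooth function of $y/\delta$, and $k^0=-\delta^{-1}\partial_y\Phi_\delta$. Therefore
$$y\,k^0=\partial_\delta\Phi_\delta.\tag{4.8}$$

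**Lemma 4.3.** *Let $z\in\mathcal M_N$, $|y|\le5\ell$ and $|\Delta|\le\lambda/10$. Then*
$$|\partial_{\varphi'}(k^\sigma-k^0)|\le C\delta^{-1}\lambda^{-3}.$$
*If moreover $\Delta=\sigma a$, then $|k^\sigma-k^0|\le C\lambda^{-4}$.*

*Proof.* **1.** Put $t=s+\ell\xi$, $B=\beta_z^\sigma/\delta$ and $\tilde B=\beta_{z'}^\sigma/\delta$. Then $\delta^2k^\sigma=\int_{|\xi|\le2}\rho(B)\,d\rho(\tilde B)$, which is a smooth functional of $B,\tilde B\in C^1[-2,2]$. In that space,
$$B=\xi+O(\ell/\lambda),\qquad\tilde B=\frac{\lambda'}\lambda\Big(\xi-\frac y\ell\Big)+O(\ell/\lambda),\qquad\partial_{\varphi'}\tilde B=\frac{\cos\varphi'}\lambda\Big(\xi-\frac y\ell\Big)+O(\ell/\lambda).$$
The leading terms are those of $k^0$. Hence $\delta^2|\partial_{\varphi'}(k^\sigma-k^0)|\le C\ell/\lambda^2$, which is the first claim.

**2.** If $\Delta=\sigma a$, the two lines are parallel. Then $\tilde B=B-D$ with $D=\beta_z^\sigma(s')/\delta$, and $\delta^2k^\sigma=-G'(D)$. The trapezoid rule gives
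$$D=D_0+O(\ell^3/\delta),\qquad D_0=(\lambda+\lambda')y/(2\delta).$$
Put $\eta=(\lambda'-\lambda)/(\lambda'+\lambda)$, so that $\eta=O(\ell/\lambda)$. We have
$$\delta^2k^0=\int\rho\big((1-\eta)(\xi+D_0/2)\big)\,d\rho\big((1+\eta)(\xi-D_0/2)\big).$$
Replacing $\xi$ by $-\xi$ and integrating by parts shows that this is even in $\eta$. It therefore equals $-G'(D_0)+O(\eta^2)$. Both $\ell^3/\delta$ and $\eta^2$ are $O(\delta^2\lambda^{-4})$. ∎

**Lemma 4.4.** *Let $F$ be real, bounded by $1$, and supported in $\mathcal M_N$. Then, uniformly in $N$, $\delta$ and $R$,*
$$\sum_\sigma W^\sigma(F,F)=-\iint\sqrt{\kappa(s)\kappa(s')}\,\Big(\int_{-1}^1h_R'(\Delta-\tau a)\,d\tau\Big)\,\partial_\delta\Phi_\delta\;F(z)F(z')\,d\mu\,d\mu+O(1).\tag{4.9}$$

*Proof.* **1. Replacing $k^\sigma$ by $k^0$.** Restrict (4.6) to $\varphi\in I_i$ and $|y|\le5\ell$. The pairs $(s,s')$ then have measure $O(\delta/\lambda_i)$, and the densities of $\mu$ contribute $O(\lambda_i^2)$.

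Write $k^\sigma-k^0$ as its value at $\varphi'=\varphi+\sigma a$ plus a remainder. The first part is $O(\lambda_i^{-4})$ and does not depend on $\varphi'$. For fixed $s,s'$, convolution with $h_R$ is bounded on $L^2(d\varphi)$. This part therefore contributes at most
$$C\,\frac\delta{\lambda_i}\cdot\lambda_i^2\cdot\lambda_i^{-4}\cdot\lambda_i=C\,\frac{\delta}{\lambda_i^2}.$$
The remainder is $O(\delta^{-1}\lambda_i^{-3}|\Delta-\sigma a|)$. By the second bound in (4.2), it contributes at most
$$C\,\frac\delta{\lambda_i}\cdot\lambda_i^2\cdot\delta^{-1}\lambda_i^{-3}\cdot\frac{\lambda_i}N=\frac C{N\lambda_i}.$$
Both bounds have bounded sum over $\lambda_i^2\gtrsim1/N$.

**2. Replacing $\bar\kappa$ by a kernel of rank one.** We are left with the kernel
$$[h_R(\Delta-a)-h_R(\Delta+a)]\,k^0=-\bar\kappa\,m(\Delta)\,k^0,\qquad m(\Delta)=y\int_{-1}^1h_R'(\Delta-\tau a)\,d\tau .$$
By (4.8), it remains to replace $\bar\kappa$ by $\sqrt{\kappa(s)\kappa(s')}$.

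Restrict to $\varphi\in I_i$, $\varphi'\in\tilde I_i$ and $|y|\le C\delta/\lambda_i$. From (4.2) and $R\le\delta^{-2}$,
$$|\hat m|\le C\min(1/\bar\kappa,\,R|y|)\le\frac C{\bar\kappa+\delta\lambda_i}.$$
On this set $|k^0|+\lambda_i|\partial_{\varphi'}k^0|\le C\delta^{-2}$. By the fundamental theorem of calculus in $\varphi'$, the kernel $k^0$ is a superposition, of total weight $O(\delta^{-2})$, of products of a function of $\varphi$ and a function of $\varphi'$, both bounded by $1$. We may thus apply the $L^2$ bound for convolution with $m$ at fixed $s,s'$. The error is at most
$$C\lambda_i^3\delta^{-2}\int_{|y|\le C\delta/\lambda_i}\int_{d(s)\ge2|y|}\frac{\big|\bar\kappa-\sqrt{\kappa(s)\kappa(s+y)}\big|}{\bar\kappa+\delta\lambda_i}\,ds\,dy .$$
Since $L$ is large, $\delta\lambda_i\ge|y|^3$ here. Lemma A.1 bounds the expression by $C\lambda_i+C(\delta/\lambda_i^2)^{1/3}$, which again has bounded sum. ∎

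### 4.3. Proof of Proposition 4.1

**1.** Let $F=f\,1_{\mathcal M_N}$. By invariance, the same $F$ serves for incoming and outgoing rays. We have
$$W^\sigma(F,F)-W^\sigma(w^\sigma,w^\sigma)=W^\sigma(F-w^\sigma,F)+W^\sigma(w^\sigma,F-w^\sigma).$$
Two collisions interact in (4.6) only if their lines are within $C/N$ of each other. By Lemma 3.1(a), all four arguments on the right may be restricted to $\{\operatorname{cl}(\Lambda^\sigma_z)\le C/N\}$. This set has measure $O(1/N)$, so Lemma 4.2 gives
$$N\int_0^{1/N}\sup_R\big|W^\sigma(F,F)-W^\sigma(w^\sigma,w^\sigma)\big|\,d\delta\le C.\tag{4.10}$$
The same bound holds at transparent walls. There the outgoing term $W^+(F,F)$ of one copy cancels the incoming term $W^-(F,F)$ of the other, because the copies have opposite orientations.

**2.** Fix $R_*\geq N$, take $R=\min(R_*,\delta^{-2})$, and integrate (4.9) over $0<\delta<1/N$. We have $h_R'(t)=\int_N^R-rG''(rt)\,dr$. At fixed $r$, the variable $\delta$ runs up to $\delta_r=\min(1/N,r^{-1/2})$. Also $\Phi_\delta\to0$ as $\delta\to0$ when $y\ne0$. By Fubini, the main term integrates to
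$$-\int_N^{R_*}\!r\int_{-1}^1\iint\sqrt{\kappa(s)\kappa(s')}\;(-G'')\big(r(\Delta-\tau a)\big)\;\Phi_{\delta_r}(z,z')\,F(z)F(z')\,d\mu\,d\mu\,d\tau\,dr .$$
The function $-G''$ is positive definite, and
$$\Delta-\tau a=(\varphi'+\tau\alpha(s'))-(\varphi+\tau\alpha(s)).$$
The kernel is thus a product of three positive semidefinite kernels. By Schur's product theorem, the displayed quantity is nonpositive.

Lemma 4.2 allows us to let $R_*\to\infty$ by dominated convergence. With $R=\delta^{-2}$ we obtain
$$N\int_0^{1/N}\sum_\sigma W^\sigma(F,F)\,d\delta\le C.$$

**3.** Combining this with (4.3), (4.4) and (4.10) gives $N\int_0^{1/N}V_N\,d\delta\le C$. Since $V_N\ge0$, there is $\delta\in[1/(2N),1/N]$ with $V_N\le2C$. For this $\delta$,
$$V_N=N^{-1}\|\rho_{1/N}*_\theta Yu\|_{L^2}^2+O(1/N),\qquad\nabla(\rho_{1/N}*_\theta u)=v_\theta^\perp\,(\rho_{1/N}*_\theta Yu)+O(1).$$
This proves (4.1) with $w$ in place of $f$. Finally, $\|f-w\|^2_{L^2}\le C/N$ by Lemma 3.1(b), so the difference contributes $O(N)$. ∎

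## 5. Invariant functions at curved walls

We say that $f$ *jumps along* a nonzero tangent vector at $z\in\mathcal M$ if its blow-ups at $z$ converge in $L^1_{\rm loc}$ to the indicator of a half-plane whose boundary contains that vector.

**Lemma 5.1.** *Let $\xi\mapsto z(\xi)$ be a compact embedded $C^1$ arc in $\mathcal M$. The set $E$ of parameters at which $\dot z(\xi)$ is diverging and $f$ jumps along $\dot z(\xi)$ has measure zero.*

*Proof.* Suppose that $|E|>0$.

**1. Singular trajectories.** Let $E_m\subset E$ be the set of parameters whose forward trajectory first becomes singular at the end of its $m$-th flight. We claim that $E_m$ is discrete.

Otherwise, distinct points $\xi_n\in E_m$ converge to some $\xi_0\in E_m$. Along a subsequence their singular points converge to a point $x_*$. It is a corner on the limiting ray, or a point where that ray is tangent to a wall, so it is not the starting point of the ray. Since the beam diverges, the inverse function theorem shows that rays with nearby parameters are disjoint near $x_*$. But rays through a common corner meet there, and tangent lines at nearby points of a convex wall meet near those points. This proves the claim.

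After discarding countably many parameters, all forward trajectories from $z(E)$ are regular. They exist for all time by Lemma B.1.

**2. Returns.** Let $\mathcal R$ be the first return map of $T$ to $z(E)$, written in the parameter $\xi$. It is injective. Each $T^m$ is a local diffeomorphism that preserves $f$, so it sends jump directions to jump directions. Hence, for a return at the $m$-th collision,
$$dT^m\,\dot z(\xi)=\mathcal R'(\xi)\,\dot z(\mathcal R\xi).$$
Put $\nu(\xi)=p(0)+j(0)$. Then (3.1) gives $\nu(\mathcal R\xi)|\mathcal R'(\xi)|>\nu(\xi)$. If $\mathcal R$ were defined almost everywhere on $E$, we would have
$$\int_E\nu\ge\int_{\mathcal R(E)}\nu>\int_E\nu.$$
So the set $E'$ of parameters that never return has positive measure. The forward trajectories $(x(\xi,t),\theta(\xi,t))$ with $\xi\in E'$ are injective in $t$ and pairwise disjoint.

**3. Energy.** Let $K\subset E'\times(0,\infty)$ be compact and contain no collision times. The map
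$$\Psi(\xi,t,b)=\big(x(\xi,t)+bv^\perp_{\theta(\xi,t)},\ \theta(\xi,t)\big)$$
has Jacobian $p$. It is injective on $K\times\{0\}$, and hence on $K\times[-b_0,b_0]$ for some $b_0>0$.

At $\Psi(\xi,t,0)$, the blow-ups of $f$ converge to the indicator of a half-space. In the frame $(X,Y,\partial_\theta)$ its boundary is spanned by $(1,0,0)$ and $(0,j,p)$. Put $A=1+j/p$. The mollifiers centered at $b=\pm A/N$ lie on opposite sides of this plane. So the two values $f_N\circ\Psi(\xi,t,\pm A/N)$ differ by $1-o(1)$.

Cauchy–Schwarz in $b$, Fatou's lemma and (4.1) now give
$$\int_K\frac{p^2}{2(p+j)}\,d\xi\,dt\le C,$$
with $C$ independent of $K$. But by (3.1),
$$\frac{p^2}{p+j}\ge\frac{p(0)}{1+t+j(0)/p(0)},$$
which is not integrable in $t$. This is a contradiction. ∎

On each wall, let $\mathcal Z$ be the set of accumulation points of $\{\kappa=0\}$. A *gap* is a component of the complement of $\mathcal Z$ in the interior of the wall.

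**Proposition 5.2.** *For each gap $U$ there is $c_U\in\{0,1\}$ such that $f=c_U$ almost everywhere on $U\times(0,\pi)$.*

*Proof.* **1.** The Fourier transform of $\varrho_\delta\otimes\rho_{1/N}$ is at least $1/2$ on frequencies of size at most $cN$. By (4.1), after multiplication by a cutoff, the part of $\nabla f$ with frequencies below $cN$ has squared norm $O(N)$. This says that $Yf$ belongs locally to the Besov space $B^{-1/2}_{2,\infty}$.

Locally $f$ is a function of the line $(b,\theta)$, and $Y=\partial_b$. We transfer this information to $\mathcal M$ by the $C^2$ local diffeomorphisms $z\mapsto\Lambda^\pm_z$. Since $B^{-1/2}_{2,\infty}=(H^{-1},L^2)_{1/2,\infty}$, the space is preserved by such maps and by $C^1$ multipliers [BL, Chapter 6]. We obtain
$$(\partial_s\pm\kappa\,\partial_\varphi)f\in B^{-1/2}_{2,\infty,\rm loc}(\mathcal M).$$
Where $\kappa>0$ these two vector fields are independent, so $f\in B^{1/2}_{2,\infty,\rm loc}$ there. As $f$ is an indicator, we have locally
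$$\|f(\cdot+h)-f\|_{L^1}=\|f(\cdot+h)-f\|_{L^2}^2\le C|h|.$$
Thus $f$ has locally bounded variation on $\{\kappa>0\}\times(0,\pi)$.

**2.** We use De Giorgi's structure theorem [AFP, Theorem 3.59]. It implies that if a planar indicator of locally bounded variation is not locally constant, then it jumps along the tangent of some $C^1$ arc on a set of positive length.

Time reversal replaces $f(s,\varphi)$ by the invariant function $f(s,\pi-\varphi)$. We may therefore assume that $\dot s\,\dot\varphi\le0$ on a subset of positive length. Since $\kappa>0$, the tangent is diverging there, contrary to Lemma 5.1. So $f$ is locally constant on $\{\kappa>0\}\times(0,\pi)$.

**3.** The zeros of $\kappa$ in a gap are isolated. If $f$ took different values on the two sides of such a zero $s_0$, it would jump along the segment $\{s=s_0\}$. The tangent of this segment is diverging, so Lemma 5.1 excludes this as well. ∎

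## 6. Replacement of the table by a polygon

We return to the uncut table. From now on $\delta\to0$ is the basic parameter, and constants do not depend on it.

### 6.1. The flat surface

Call a gap *long* if its length is at least $5\delta^{1/5}$. For each end of a long gap that is not a corner, mark a point of the gap whose distance from that end lies in $[\delta^{1/5},2\delta^{1/5}]$. Let $\mathcal P_1$ be the set of marks and $\mathcal P_0$ the set of corners.

There are $O(\delta^{-1/5})$ marks. Choosing them one at a time, we can make them $\delta^{3/5}$-separated, since the earlier ones exclude a length $O(\delta^{2/5})$. They are at distance at least $c\delta^{1/5}$ from $\mathcal P_0$.

The set $\mathcal P=\mathcal P_0\cup\mathcal P_1$ cuts the walls into arcs. The middle arc of each long gap is called *thick*, and the other arcs are called *thin*. For small $\delta$, every point of a thin arc is within $5\delta^{1/5}$ of $\mathcal Z$. Since $\kappa$ vanishes to infinite order on $\mathcal Z$,
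$$\kappa\le C\delta^8\quad\text{on thin arcs}.\tag{6.1}$$

The *lens* of an arc is the convex region between the arc and its chord. It lies on the side opposite to $Q$. Attach all lenses along their arcs to the completion of $Q$ in its path metric, ignoring any overlaps in the ambient space. This gives a compact flat surface $\tilde Q$ with polygonal boundary. Let $\hat Q\subset\tilde Q$ be obtained by attaching only the thick lenses.

Extend $f$ by $c_U$ on the thick lens of each long gap $U$. By Proposition 5.2, *the extended function is invariant for the billiard in $\hat Q$.*

Let $\Sigma$ be the double of $\tilde Q$. It is an oriented flat surface of bounded area, with cone points over $\mathcal P$. Functions on $\hat Q\times S^1$ are extended by zero to the thin lenses and lifted to the unit tangent bundle of $\Sigma$. Let $B_i(t)\subset\Sigma$ be the $t$-neighborhood of $\mathcal P_i$, and put
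$$\Sigma^\circ=\Sigma\setminus\big(B_0(3\delta)\cup B_1(3\delta)\big).$$
Norms over subsets of $\Sigma$ include integration in $\theta$.

Let $c_*$ be the function equal to $c_U$ within $2\delta^{9/10}$ of each mark in $U$, and to zero elsewhere.

**Lemma 6.1.** *We have $\|f-c_*\|^2_{L^2(B_1(2\delta^{9/10}))}=o(\delta^2)$.*

*Proof.* Let $t=2\delta^{9/10}$, and let $P\in U$ be a mark. Its distance from the corners and from the ends of $U$ is much larger than $\sqrt t$. Take coordinates centered at $P$ with $U$ tangent to the $x_1$-axis.

In the box $|x_1|\le2\sqrt t$, $|x_2|\le Ct$, every wall has slope $O(\sqrt t)$. Otherwise, having bounded curvature, it would cross $U$. The $t$-ball about $P$ in $\tilde Q$ therefore lies in the strip between $U$ and the next wall, if there is one, together with the lenses attached to these two walls.

Consider a point of the strip within $t$ of $P$. Any flight through it with absolute slope at least $C\sqrt t$ has an endpoint on $U$, so $f=c_U$ on it. If the ball meets a thick lens of the opposite wall, such flights join that arc to $U$, and the constant on that lens is also $c_U$.

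The ball thus contributes $O(t^{5/2})$, apart from thin lenses, whose total area is $O(\delta^8)$. Summing over the marks gives $O(\delta^{9/4-1/5})=o(\delta^2)$. ∎

### 6.2. Regularization

If $\operatorname{dist}(x,\mathcal P)>\delta$, the exponential map of $\Sigma$ at $x$ is a local isometry on the disc of radius $\delta$. Define $Mg(x,\theta)$ by pulling $g$ back to this disc and convolving with $\varrho_\delta\otimes\rho_{\delta^3}$. The disc need not embed, so cusps require no special treatment.

Reversing geodesic segments preserves measure. Hence $M$ is symmetric and has norm at most one on $L^2$. Let $\bar M$ be the same operator with $\varrho$ replaced by the normalized indicator of the unit disc. Then
$$|Mg|+\delta|\nabla Mg|\le C\bar M|g|.$$
We write $g_m$ for the $m$-th angular Fourier mode of $g$, and $1_Q$ for the indicator of the two copies of $Q$ in $\Sigma$.

**Lemma 6.2.**

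(a) *Let $|g|\le1$ on $\hat Q\times S^1$, and let $g$ be Lipschitz along trajectories with derivative $|\dot g|\le C/\delta$. Then*
$$\|XMg-M\dot g\|_{L^2(\Sigma^\circ)}\le C\delta^2.$$

(b) *If $\nabla f_k\in L^2(Q)$ for all $k$, then for each $m$,*
$$\|\nabla(Mf)_m-1_Q\nabla f_m\|_{L^2(\Sigma^\circ)}\to0.$$

*Proof.* **1.** Let $\phi$ be a test function supported away from $\mathcal P$, with restrictions $\phi_1,\phi_2$ to the two sheets. Integrate $gX\phi+\dot g\phi$ along flights in both copies of $\hat Q$. Since $g$ obeys the law of reflection, the result is, up to sign,
$$\int_{\partial\hat Q}\int_{S^1}g\,(v\cdot n)\,\big[\phi_1(x,v)-\phi_2(x,R_xv)\big]\,d\theta\,ds.\tag{6.2}$$
Here $n$ is the unit normal and $R_x$ is reflection in the tangent line at $x$. The bracket vanishes on the sides of $\tilde Q$. By (6.1), a thin arc and its tangent are within $O(\delta^8)$ of its chord. So (6.2) is $O(\delta^8\|\phi\|_{C^1})$.

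Put $r=M(Xg-\dot g)$ on $\Sigma^\circ$, with $Xg$ taken in the sense of distributions. Since $\|M\phi\|_{C^1}\le C\delta^{-3}\|\phi\|_\infty$, duality gives $\|r\|_{L^1}\le C\delta^5$. Also $|r|\le C/\delta$, so $\|r\|_{L^2}\le C\delta^2$. The commutator $[X,M]g$ comes only from the angular convolution and is $O(\delta^3/\delta)$. This proves (a).

**2.** In (b), each $f_k$ has a Sobolev trace on the walls. Since $f$ is constant on flights, its restrictions to parallel curves converge locally in $L^1$ to its boundary values. The trace of $f_k$ is therefore the $k$-th mode of those boundary values.

We may now integrate by parts as in step 1, for both $X$ and $Y$, against test functions of a fixed mode. There is no jump across thick arcs. For $Y$ the boundary term is (6.2) with $v^\perp\cdot n$ in place of $v\cdot n$. Let $M_x$ be the spatial part of $M$. By duality,
$$\|\nabla M_xf_m-M_x(1_Q\nabla f_m)\|_{L^1(\Sigma^\circ)}\le C_m\delta^7 .$$

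Let $\Xi$ be a smooth field with compact support in the two copies of $Q$, and put $A=\nabla M_xf_m-M_x\Xi$. For small $\delta$ we have $|A|\le C/\delta$. Pairing the last estimate with $A$ gives
$$\|A\|^2\le C_m\delta^6+\|A\|\,\|1_Q\nabla f_m-\Xi\| .$$
Let $\delta\to0$, and then let $\Xi\to1_Q\nabla f_m$ in $L^2$. The angular convolution acts on mode $m$ by a scalar tending to one, so (b) follows. ∎

Let $\zeta$ be a cutoff equal to $0$ within $3\delta$ of $\mathcal P$ and to $1$ beyond $4\delta$, with $|\nabla\zeta|\le C/\delta$. For the rest of the proof, set
$$u=\zeta\,Mf+(1-\zeta)\,c_* .$$
Then $|\nabla u|\le C/\delta$, and
$$\|\nabla u\|_{L^2(B_1(\delta^{9/10}))}\to0,\qquad\delta\|\nabla u\|_{L^2(\Sigma)}\to0.\tag{6.3}$$
The first limit follows from Lemma 6.1. For the second, note that $\delta\nabla u$ is bounded and tends to zero in $L^2$ over compact subsets of $Q$. In a thick lens it vanishes at distance more than $4\delta$ from the boundary of the lens. The remaining part of the lenses has area $O(\delta)$.

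## 7. Conclusion of the proof

The next lemma is a bilinear form of the mode estimate in [OA], which rests on the identities of [FM]. We write $|\cdot|_x$ for the $L^2$ norm on the circle over $x$.

**Lemma 7.1.** *Let $u,u'$ be Lipschitz on the unit tangent bundle of $\Sigma$ and constant near each cone point. Then $D_m(u,u')=\langle\nabla u_m,\nabla u'_m\rangle$ satisfies*
$$|D_m(u,u')|\le2\int_\Sigma\big(|Xu|_x|\nabla u'|_x+|\nabla u|_x|Xu'|_x\big)\,dx .$$

*Proof.* The operators $\eta_\pm=\frac12(X\mp iY)$ shift modes by $\pm1$. Flat charts change the coefficients of $u_k$ and $u'_k$ by the same constant phase. Thus $u_k\,d\overline{u'_k}$ is a global form, supported away from the cone points. Stokes' theorem gives
$$D_k=4\langle\eta_+u_k,\eta_+u_k'\rangle=4\langle\eta_-u_k,\eta_-u'_k\rangle .$$
We have $(Xu)_k=\eta_+u_{k-1}+\eta_-u_{k+1}$ and $-i(Yu)_k=\eta_+u_{k-1}-\eta_-u_{k+1}$. Therefore
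$$D_{k-1}-D_{k+1}=2\langle(Xu)_k,-i(Yu')_k\rangle+2\langle-i(Yu)_k,(Xu')_k\rangle .$$
Sum over $k=m+1,m+3,\dots$, use $D_k\to0$, and apply Cauchy–Schwarz on each circle. ∎

### 7.1. Proof of Theorem 2

**1. A weighted norm.** For $0<\delta\le\varepsilon\le1$ put
$$\omega(x)=\frac\delta\varepsilon+\frac1\delta\exp\Big(-\frac{\operatorname{dist}(x,\mathcal P_1)}\delta\Big).$$
This weight changes by a bounded factor over distance $\delta$. Let $\Sigma'=\Sigma\setminus B_0(4\delta)$, and define
$$\|g\|_\omega^2=\int_{\Sigma'}\Big(\frac{|Xg|_x^2}{\delta\omega}+\delta\omega\,|\nabla g|_x^2\Big)\,dx .$$
We claim that, for fixed $\varepsilon$,
$$\|u\|_\omega\to0\quad\text{as }\delta\to0.\tag{7.1}$$

On $B_1(4\delta)$ we have $\delta\omega\ge e^{-4}$, and the first term is handled by (6.3). On the rest of $\Sigma'$ we have $\delta\omega\ge\delta^2$, while $\|Xu\|\le C\delta^2$ by Lemma 6.2(a). The second term tends to zero by (6.3), because the exponential in $\omega$ is $O(\delta^\infty)$ outside $B_1(\delta^{9/10})$. This proves (7.1).

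The set $B_0(4\delta)$ has area $O(\delta^2)$, so Lemma 7.1 gives $D_m(u,u)\le C$. Since $u\to f$ locally in $L^2(Q\times S^1)$, we conclude that $\nabla f_m\in L^2(Q)$ for every $m$. Lemma 6.2(b) and (6.3) then yield
$$\|\nabla u_m-1_Q\nabla f_m\|_{L^2(\Sigma')}\to0.\tag{7.2}$$

**2. Truncation along the flow.** Let $\mathcal B\subset\hat Q$ consist of the points whose ambient position is within $5\delta$ of a corner of $Q$. Its area is $O(\delta^2)$, and its relative boundary has length $O(\delta)$. For a trajectory $x(t)$ of the billiard in $\hat Q$, define at its initial state
$$\chi=\sup\Big\{\exp\Big(-\Big|\int_0^t\omega(x(t'))\,dt'\Big|\Big):t\in\mathbb R,\ x(t)\in\mathcal B\Big\},$$
with $\sup\emptyset=0$. Then $\chi=1$ over $\mathcal B$, and $|\dot\chi|\le\omega\chi$.

Every state outside $\mathcal B$ with $\chi>0$ lies on an excursion that begins or ends on $\partial\mathcal B$. Each such endpoint contributes at most $1/2$ to $\int\omega\chi^2\,dt$ along the excursion. The flux through $\partial\mathcal B$ is $O(\delta)$. Including the contribution of $\mathcal B$ itself, we get
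$$\iint\omega\chi^2\,dx\,d\theta\le C\delta,\qquad\text{and hence}\qquad\|\chi\|_{L^2}^2\le C\varepsilon.\tag{7.3}$$
Here and below $C$ is independent of $\varepsilon$.

Put $u'=\zeta M(\chi f)$. On $\Sigma'$, Lemma 6.2(a) gives
$$|Xu'|\le C\omega\bar M\chi+|r|\quad\text{with }\|r\|_{L^2}\le C\delta^2,\qquad|\nabla u'|\le C\delta^{-1}\bar M\chi .$$
The derivative of $\zeta$ near $\mathcal P_1$ is included in the first bound, because $\delta^{-1}\le C\omega$ there. For this reason the number of marks does not enter. By (7.3) and Lemma 7.1,
$$\|u'\|_\omega\le C,\qquad D_m(u',u')\le C,\qquad\|u'\|_{L^2}\le C\sqrt\varepsilon.\tag{7.4}$$

**3. The limit.** The difference $u-u'$ vanishes over $B_0(4\delta)$. Lemma 7.1, (7.1) and (7.4) therefore give, for fixed $\varepsilon$,
$$|D_m(u-u',u)|\le C\,\|u-u'\|_\omega\,\|u\|_\omega\to0 .$$
By (7.2) and (7.4), this means that
$$\|1_Q\nabla f_m\|^2=\lim_{\delta\to0}\,\langle\nabla u'_m,1_Q\nabla f_m\rangle_{L^2(\Sigma')} .$$

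Let $\Xi$ be a smooth field with compact support in the two copies of $Q$. Integrating $\langle\nabla u'_m,\Xi\rangle$ by parts and using (7.4), we find
$$\|1_Q\nabla f_m\|^2\le C\|1_Q\nabla f_m-\Xi\|+C_\Xi\sqrt\varepsilon .$$
Let $\varepsilon\to0$, and then let $\Xi\to1_Q\nabla f_m$ in $L^2$. We obtain $\nabla f_m=0$ in $Q$ for every $m$. Since $Q$ is connected, $f$ depends only on $\theta$. ∎

### 7.2. Proof of Theorem 1

**1.** By Theorem 2, a bounded invariant function has the form $f(\theta)$. The law of reflection gives $f(2\alpha(s)-\cdot)=f$ in $L^2(S^1)$ for almost every $s$, and hence for every $s$ by continuity. So $f$ is invariant under rotation by $2(\alpha(s)-\alpha(s'))$ for all boundary points $s,s'$.

Unless $Q$ is a rational polygon, one of these angles lies outside $\pi\mathbb Q$, and $f$ is constant. In a rational polygon, $\cos(2q(\theta-\alpha))$ is a nonconstant invariant function, where $\alpha$ is the direction of one wall and $q$ is a suitable positive integer.

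**2.** Suppose that some wall is not straight. The flow is then ergodic, and so is $T$. Follow a diverging vector. Just after a reflection we have $p\ge2\kappa j$, so the next flight, of length $\tau$, multiplies $j$ by at least $1+2\kappa\tau$. Since $j=\lambda|\dot s|$ at a collision, Birkhoff's theorem gives
$$\liminf_{n\to\infty}\frac1n\log\|dT^n\|\ge\frac1{\mu(\mathcal M)}\int_{\mathcal M}\log(1+2\kappa\tau)\,d\mu>0$$
almost everywhere. ∎

## 8. Examples

**Proposition 8.1.** *Let $\mathcal O$ be a nonempty finite union of disjoint compact convex bodies with $C^\infty$ boundaries.*

1. *If $\mathcal O$ lies in the interior of a polygon or in a flat two-torus, the billiard in its complement is ergodic and has a positive Lyapunov exponent.*
2. *If $\mathcal O\subset\mathbb R^2$, almost every trajectory in $\mathbb R^2\setminus\mathcal O$ escapes to infinity.*

*Proof.* The first statement is a case of Theorem 1. For the second, enclose $\mathcal O$ in a triangle. By the first statement, almost every trajectory inside the triangle reaches one of its sides. In the exterior billiard it then leaves for good. ∎

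The boundary of $\mathcal O$ may contain segments, and its curvature may vanish on a Cantor set of positive length. Theorem 1 also applies to any polygon in which at least one side is replaced by a dispersing arc, which is the setting of [Gu, Problem 4].

## Appendix A. An inequality for nonnegative curvature

The lemma below plays the role that the Fefferman–Phong inequality [FP] has in positive commutator arguments. Its proof uses a variant of Glaeser's inequality [Gl].

**Lemma A.1.** *Let $\kappa$ be the curvature of a wall, and let $\bar\kappa$ be its mean between $s$ and $s+y$. If $y\ne0$ and $\eta\ge|y|^3$, then*
$$\int_{d(s)\ge2|y|}\frac{\big|\bar\kappa-\sqrt{\kappa(s)\kappa(s+y)}\big|}{\bar\kappa+\eta}\,ds\le C\big(|y|+y^2\eta^{-2/3}\big).$$

*Proof.* If $\kappa$ is positive and $C^1$, the integrand is $O(|y|)$. We may thus assume that $\kappa\in C^3$ and $\kappa\ge0$.

**1.** Nonnegativity and Taylor's formula give $|\kappa'|t\le\kappa+|\kappa''|t^2+Ct^3$ for $0<t\le d$. Taking $t=\min(d,\sqrt{\kappa/|\kappa''|},\kappa^{1/3})$, we get
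$$\frac{(\kappa')^2}\kappa\le C\Big(|\kappa''|+\kappa^{1/3}+\frac\kappa{d^2}\Big).\tag{A.1}$$
The left side is read as zero where $\kappa=0$.

Let $J$ be the interval between $s$ and $s+y$. The numerator in the lemma is at most
$$\Big|\bar\kappa-\frac{\kappa(s)+\kappa(s+y)}2\Big|+\frac12\Big(\sqrt{\kappa(s+y)}-\sqrt{\kappa(s)}\Big)^2\le|y|\int_J\Big(|\kappa''|+\frac{(\kappa')^2}\kappa\Big).$$
On $J$, the function $\kappa$ is within $C|y|^3$ of a quadratic polynomial. By equivalence of norms on such polynomials, $\kappa+\eta\le C(\bar\kappa+\eta)$ on $J$. By Fubini and (A.1), the integral in the lemma is at most
$$Cy^2\int_{d\ge|y|}\Big(\frac{|\kappa''|+\kappa^{1/3}}{\kappa+\eta}+\frac1{d^2}\Big)\,ds .$$
The last term contributes $O(|y|)$, and $\kappa^{1/3}/(\kappa+\eta)\le\eta^{-2/3}$.

**2.** It remains to show that $\int|\kappa''|/(\kappa+\eta)\,ds\le C\eta^{-2/3}$. This is clear on the set where $|\kappa''|\le\eta^{1/3}$.

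Since $\kappa''$ is Lipschitz, the set $\{A<|\kappa''|\le2A\}$ is covered by $O(1/A)$ intervals on which $|\kappa''|\ge A/2$. On each of them, $\{\kappa\le t\}$ has length $O(\sqrt{t/A})$. Hence $\int(\kappa+\eta)^{-1}ds\le C(A\eta)^{-1/2}$ on each interval. The whole set therefore contributes $O((A\eta)^{-1/2})$. Summing over $A=2^n\eta^{1/3}$, $n\ge0$, finishes the proof. ∎

## Appendix B. Reflections do not accumulate

The following fact is standard under the usual curvature hypotheses [CM, Chapter 2]. We include a proof that covers flat cusps.

**Lemma B.1.** *A trajectory that avoids corners and tangencies makes finitely many reflections in finite time.*

*Proof.* A ray cannot hit the same wall twice in succession. If the reflections accumulated, the trajectory would therefore converge to a corner, alternating between the two walls of one sector. Put the corner at the origin and the bisector of the sector along the positive $x_1$-axis. A reflection with inward normal $n$ increases the velocity component $v_1$ by $2|v\cdot n|\,n_1\ge0$. These increments $\Delta_k$ are summable.

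Suppose that the sector has positive angle. This angle is less than $2\pi$ by convexity of the walls, so $n_1\ge c>0$. The velocity then converges. The trajectory approaches the origin from a single direction, which must be the direction of both walls. This is impossible.

In a cusp, the walls are $x_2=\pm g_\pm(x_1)$, with $g_\pm\ge0$ convex and vanishing at $0$. Let $t_k\to0$ be the abscissas of the reflections. The component $v_1$ stays negative and is nondecreasing, so $|v_2|$ is eventually bounded below. Hence $\Delta_k\ge cg_\pm'(t_k)\ge cg_\pm(t_k)/t_k$, and
$$t_k-t_{k+1}\le C\big(g_\pm(t_k)+g_\mp(t_{k+1})\big)\le Ct_k(\Delta_k+\Delta_{k+1}).$$
It follows that $\prod_kt_{k+1}/t_k>0$, contrary to $t_k\to0$. ∎

## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford Univ. Press, 2000.

[BL] J. Bergh, J. Löfström, *Interpolation Spaces*, Springer, 1976.

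[BS] L. Bunimovich, Ya. Sinai, On a fundamental theorem in the theory of dispersing billiards, *Math. USSR Sb.* 19 (1973).

[CM] N. Chernov, R. Markarian, *Chaotic Billiards*, Amer. Math. Soc., 2006.

[CS] N. Chernov, N. Simányi, Upgrading the local ergodic theorem for planar semi-dispersing billiards, *J. Stat. Phys.* 139 (2010); arXiv:0705.4125.

[CZ] N. Chernov, H.-K. Zhang, A family of chaotic billiards with variable mixing rates, *Stoch. Dyn.* 5 (2005).

[CFS] I. Cornfeld, S. Fomin, Ya. Sinai, *Ergodic Theory*, Springer, 1982.

[Es] G. Eskin, Inverse boundary value problems in domains with several obstacles, *Inverse Problems* 20 (2004).

[FP] C. Fefferman, D. H. Phong, On positivity of pseudo-differential operators, *Proc. Natl. Acad. Sci. USA* 75 (1978).

[FM] G. Forni, N. Moll, Cohomological equation for geodesic flows on flat surfaces, preprint, 2025.

[Gl] G. Glaeser, Racine carrée d'une fonction différentiable, *Ann. Inst. Fourier* 13 (1963).

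[Gu] E. Gutkin, Billiard dynamics: an updated survey with the emphasis on open problems, *Chaos* 22 (2012); arXiv:1301.2547.

[IS] J. Ilmavirta, M. Salo, Broken ray transform on a Riemann surface with a convex obstacle, *Comm. Anal. Geom.* 24 (2016).

[KMS] S. Kerckhoff, H. Masur, J. Smillie, Ergodicity of billiard flows and quadratic differentials, *Ann. of Math.* 124 (1986).

[KSS] A. Krámli, N. Simányi, D. Szász, A "transversal" fundamental theorem for semi-dispersing billiards, *Comm. Math. Phys.* 129 (1990).

[Le] T. Lefeuvre, On the singular set of the geodesic flow on nonpositively curved surfaces, arXiv:2610.16612.

[Mu] R. Mukhometov, The reconstruction problem of a two-dimensional Riemannian metric, and integral geometry, *Dokl. Akad. Nauk SSSR* 232 (1977).

[OA] OpenAI, Ergodicity of triangular billiards with an irrational angle, preprint, September 2026, github.com/openai/math.

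[Re] J. Reháček, On the ergodicity of dispersing billiards, *Random Comput. Dynam.* 3 (1995).

[RRW] F. Rodriguez Hertz, J. Rodriguez Hertz, W. Wu, Ergodicity of the geodesic flow on nonpositively curved surfaces, arXiv:2610.27697.

[Si] Ya. Sinai, Dynamical systems with elastic reflections, *Russian Math. Surveys* 25 (1970).

[SC] Ya. Sinai, N. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, *Russian Math. Surveys* 42 (1987).

[Vo] Ya. Vorobets, Ergodicity of billiards in polygons, *Sb. Math.* 188 (1997).
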